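\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\Q{\mathbb{Q}}\def\Z{\mathbb{Z}}\def\C{\mathbb{C}}
\def\sln{\mathfrak{sl}_n}\def\GL{\mathrm{GL}}\def\Sg{\mathfrak{S}}
\def\Hom{\mathrm{Hom}}\def\Ev{\mathrm{Ev}}\def\id{\mathrm{Id}}
\def\Sym{\mathrm{Sym}}\def\tr{\mathrm{tr}}
\def\T{\mathcal{T}}\def\Kb{\mathcal{K}^b}
\def\ba{\mathbf{a}}\def\bb{\mathbf{b}}\def\bW{\mathbf{W}}\def\bZ{\mathbf{Z}}
\def\bff{\mathbf{f}}\def\bg{\mathbf{g}}\def\bh{\mathbf{h}}

\title{Quantum $(\mathfrak{sl}_n,V_\lambda)$ link invariant and finite-dimensional homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
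Y. Yonezawa and H. Wu refined the quantum $\sln$ invariant of links colored by fundamental representations.
We extend their refinement to all finite-dimensional representations.
The extension is a finite-dimensional bigraded homology whose Euler characteristic is the quantum invariant, and it is the only extension which respects direct sums and cabling.
We prove a branching rule and a link splitting inequality for it.
As a consequence, for every $n\geq2$ and every nontrivial irreducible coloring the homology detects the unknot, and for a nontrivial knot its dimension grows at least exponentially with the highest weight.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Link homology began with M. Khovanov's categorification of the Jones polynomial \cite{K1}.
The Jones polynomial belongs to the family of invariants of N. Reshetikhin and V. Turaev \cite{RT}, in which each component of a framed oriented link is colored by a representation of a quantum group.
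These invariants depend on the coloring through two rules.
A direct sum of representations gives a sum of invariants, and a component colored by $U\otimes U'$ can be replaced by two parallel copies colored by $U$ and $U'$.

Y. Yonezawa \cite{Y} asked whether a given quantum link invariant is the Euler characteristic of a homology.
We study a sharper form of this question.

\begin{problem}\label{problem}
Is there a finite-dimensional homology for the quantum $\sln$ link invariant with arbitrary colorings, which extends the homology for fundamental colorings and obeys both rules?
\end{problem}

\subsection{Colored Khovanov--Rozansky homology}

Let $V$ be the vector representation of $\sln$.
M. Khovanov and L. Rozansky treated the coloring $V$ \cite{KR}.
The main theorem of \cite{Y} gives a polynomial link invariant $P(D)$ which refines the quantum invariant for the colorings $\wedge^kV$.
H. Wu constructed a homology for the same colorings \cite{Wu1} and an equivariant version of it \cite{Wu2}.
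By sliding vertices through crossings and removing digons, one sees that $P(D)$ is the Poincar\'e polynomial of Wu's homology up to a monomial.
This homology was later described by foams \cite{QR1,RoW1} and shown to be functorial \cite{ETW}.

Several theories exist for other colorings.
Those of B. Webster \cite{Web} and S. Cautis \cite{Cau} allow every representation, but they are infinite-dimensional in general.
The symmetric homology of \cite{RoW2,QRS} is finite-dimensional, but it concerns only $\Sym^kV$ and differs from the Khovanov--Rozansky homology already for $k=1$.
For $n=2$, Problem \ref{problem} is answered by Khovanov's colored homology \cite{K2}; see \cite{GLW,HRW3,vM}.

The closest earlier work for general $n$ is that of E. Gorsky and P. Wedrich \cite{GW}.
They proved that the cobordisms which braid parallel components act through a symmetric group, and they defined a finite-dimensional homology for every partition as the image of a Young idempotent.
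For concentric circles in the annulus, they identified the antisymmetric part with the $\wedge^kV$-colored circle.
We do not know a proof in the literature that, for an arbitrary link and $n\geq3$, this procedure recovers the homology of Wu and Yonezawa or has the quantum invariant as its Euler characteristic.

We take from \cite{GW} the idea of applying Young idempotents to a cable.
Our action of the symmetric group is defined algebraically, in a way which makes both comparisons possible.
We neither use nor prove that it equals the action by cobordisms.

\subsection{Result of the present paper I: Homology for an arbitrary coloring}

Throughout, links are framed and oriented, and a \emph{representation} is a finite-dimensional polynomial representation of $\GL_n$ over $\Q$.
The irreducible ones are the $V_\lambda$, where $\lambda$ is a partition with at most $n$ rows.
Their restrictions exhaust the irreducible representations of $\sln$.

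Let $A_n$ be the ring of symmetric polynomials over $\Q$ in $n$ variables of degree $2$.
Let $\Kb(A_n)$ be the homotopy category of bounded complexes of finitely generated graded free $A_n$-modules.

\begin{theorem}[Theorem \ref{main1} in Section \ref{sec4.3}]\label{intro1}
For a link $L$ whose components are colored by representations $U_1,\dots,U_r$, there is a complex $C_n(L;U_1,\dots,U_r)\in\Kb(A_n)$, whose homotopy type is an invariant of the colored link, with the following properties.
\begin{itemize}
\item[(a)] If each $U_i$ is an exterior power of $V$, it is the equivariant Wu--Yonezawa complex.
\item[(b)] It takes a direct sum in any $U_i$ to a direct sum.
\item[(c)] A component colored by $U\otimes U'$ can be replaced by two parallel copies colored by $U$ and $U'$.
\end{itemize}
These properties determine it up to homotopy equivalence.
The homology
\[
H_n(L;U_1,\dots,U_r):=H\bigl(C_n(L;U_1,\dots,U_r)\otimes_{A_n}\Q\bigr)
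\]
is finite-dimensional, and its graded Euler characteristic is the Reshetikhin--Turaev invariant.
\end{theorem}

We write $P_n\in\Z_{\geq0}[t^{\pm1},q^{\pm1}]$ for the Poincar\'e polynomial of $H_n$.
It extends Yonezawa's invariant to all colorings.
An invariant of unframed links is obtained by giving each component the framing $0$.

For a knot $K$, let $K^p$ be the $p$-fold parallel, where $p=\lambda_1$, and let $\lambda'$ be the transpose of $\lambda$.
Properties (b), (c) and the dual Jacobi--Trudi identity give
\[
P_n(K;V_\lambda)=\sum_{\sigma\in\Sg_p}\mathrm{sgn}(\sigma)\,
P_n\bigl(K^p;\wedge^{\lambda_1'-1+\sigma(1)}V,\dots,\wedge^{\lambda_p'-p+\sigma(p)}V\bigr).
\]
In particular, this signed sum of Yonezawa's polynomials has nonnegative coefficients.

\subsection{Result of the present paper II: Branching, splitting and unknot detection}

We prove two lower bounds for the dimension of $H_n$.
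The first restricts the colorings to $\GL_{n_1}\times\dots\times\GL_{n_l}$ (Theorem \ref{main2}).
It extends a theorem of D. Rose and P. Wedrich \cite{RW} from exterior powers to all representations.
The second separates a link into two sublinks (Theorem \ref{main3}).
It extends the inequality of J. Batson and C. Seed \cite{BS} to all $n$ and all colorings.
Together they give the following theorem, in which $\mathrm{Kh}$ is the unreduced Khovanov homology.

\begin{theorem}[Theorem \ref{main4} in Section \ref{sec5.3}]\label{intro2}
Let $n\geq2$, let $K$ be a knot, and define $z\geq1$ by $z+z^{-1}=\dim\mathrm{Kh}(K;\Q)$.
Let $g_K$ be the diagonal $n\times n$ matrix with $\lfloor n/2\rfloor$ pairs of entries $z,z^{-1}$, followed by $1$ if $n$ is odd.
Then, for every representation $U$,
\[
\dim H_n(K;U)\geq\tr_U(g_K).
\]
If $K$ has framing $0$ and $V_\lambda$ is nontrivial on $\sln$, then $\dim H_n(K;V_\lambda)=\dim V_\lambda$ holds exactly when $K$ is the unknot.
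A nontrivial knot satisfies $\dim H_n(K;V_\lambda)\geq(2+\sqrt3)^{\lambda_1-\lambda_n}$.
\end{theorem}

The detection statement rests on the theorem of P. Kronheimer and T. Mrowka \cite{KM}.
For exterior powers it already follows from \cite{KM} and \cite{RW}.
For $n=2$, M. Hedden proved detection for the $2$-colored Khovanov homology \cite{Hed}, and J. E. Grigsby and S. Wehrli proved it for the reduced colored theories \cite{GrW}.
P. Wedrich proved exponential growth in $k$ for the $\wedge^k$-colored HOMFLY-PT homology \cite{Wed}.
In Theorem \ref{intro2} the rank $n$ stays fixed and the coloring is arbitrary.

All our results are over $\Q$.
We do not construct maps for link cobordisms.

\subsection{Organization of paper}

Section \ref{sec2} states the known results which we use.
Section \ref{sec3} relates planar diagrams to representations.
Sections \ref{sec4} and \ref{sec5} contain the main theorems.
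Three propositions used there are proved in Section \ref{sec6}.

\section{Colored planar diagrams and $\Z$-graded bimodules}\label{sec2}

As in \cite{Y}, the shifts $\{m\}$ and $[m]$ multiply a Poincar\'e polynomial by $q^m$ and $t^m$.

\subsection{Bimodule for a colored planar diagram}

For a composition $a=(a_1,\dots,a_p)$ of $d\geq0$, let $R^a$ be the ring of invariants of $\Sg_a=\Sg_{a_1}\times\dots\times\Sg_{a_p}$ in $R=\Q[x_1,\dots,x_d]$, where $\deg x_i=2$.
Suppose that $b$ is obtained from $a$ by dividing one part into two adjacent parts $k,l$.
The \emph{split} $a\to b$ is the $(R^b,R^a)$-bimodule $R^b$.
The \emph{merge} $b\to a$ is the $(R^a,R^b)$-bimodule $R^b\{-kl\}$.

A \emph{web} is a finite direct sum of shifts of composites of splits and merges.
These are the singular Bott--Samelson bimodules.
They are free of finite rank on each side, and a polynomial symmetric in all $d$ variables acts equally on the two sides.
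We write composition, that is, tensor product over $R^b$, by juxtaposition, and $1_a$ for the identity web.
Placing webs side by side is the tensor product over $\Q$, written $\boxtimes$.
The space $\Hom$ consists of bimodule maps of all degrees.

Let $S_a\colon a\to(1^d)$ and $M_a\colon(1^d)\to a$ be the complete split and merge.
Put $a!=\prod_i a_i!$ and $B_i=R\otimes_{R^{s_i}}R\{-1\}$, where $s_i=(i,i+1)$.
Since $R$ is free of rank $a!$ over $R^a$, we have, up to grading shifts,
\begin{equation}\label{digon}
M_aS_a\cong 1_a^{\oplus a!},\qquad S_aM_a\cong R\otimes_{R^a}R.
\end{equation}

\begin{theorem}[Soergel \cite{Soe}]\label{soergel}
The split Grothendieck ring of the graded additive monoidal category generated by the bimodules $R\otimes_{R^a}R$ is the Hecke algebra of $\Sg_d$.
After setting $q=1$ it is isomorphic to $\Z[\Sg_d]$ by
\[
B_i\mapsto1-s_i,\qquad R\otimes_{R^a}R\mapsto\sum_{\sigma\in\Sg_a}\mathrm{sgn}(\sigma)\sigma .
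\]
\end{theorem}

We have twisted the usual isomorphism by the sign character.
Leaving out direct summands does not change the ring, by the Krull--Schmidt property and because the $B_i$ generate the Hecke algebra.

\subsection{Complex for a colored braid}

For $0\leq j\leq\mu=\min(k,l)$, let $\Gamma_j$ be the square web $(k,l)\to(k+l-j,j)\to(l,k)$.
The Rickard complexes of the positive and negative $[k,l]$-crossings have the form
\begin{equation}\label{rickard}
\Gamma_0\to\Gamma_1\{-1\}\to\dots\to\Gamma_\mu\{-\mu\},\qquad
\Gamma_\mu\{\mu\}\to\dots\to\Gamma_1\{1\}\to\Gamma_0,
\end{equation}
with $\Gamma_0$ in homological degree $0$.
For $k=l=1$ they are $\pi\colon B_1\to R\{-1\}$ and $\iota\colon R\{1\}\to B_1$, where $\pi$ is the multiplication and $\iota(1)=x_1\otimes1-1\otimes x_2$.
The complex of a colored braid diagram is the composite of the complexes of its crossings.

\begin{theorem}[see {\cite[Section 2]{HRW1}}]\label{braid}
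These complexes satisfy the relations of the colored braid groupoid up to homotopy equivalence.
In particular, they are invertible.
A split or a merge slides over or under a strand up to homotopy equivalence, with no shift.
\end{theorem}

\subsection{Horizontal trace and closure}

The \emph{horizontal trace} $\T$ is the following graded $\Q$-linear category.
Its objects are the webs $X\colon a\to a$.
The morphisms from $X$ to $Y\colon b\to b$ are spanned by symbols $[W,f]$, where $W\colon a\to b$ is a web and $f\in\Hom(WX,YW)$.
The symbol is linear in $f$ and has the degree of $f$.
We impose the relation
\begin{equation}\label{slide}
[W,(Yg)\circ h]=[W',h\circ(gX)]\qquad(g\colon W'\to W,\ \ h\colon WX\to YW').
\end{equation}
Composition is $[W',f']\circ[W,f]=[W'W,(f'W)\circ(W'f)]$.

Maps between webs are the same as linear combinations of braid-like foams, modulo the relations which hold in the $\mathfrak{gl}_n$ foam evaluation for every $n$ \cite{KRW}.
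Thus $\T$ is a category of webs and foams in the annulus \cite{QR2,KRW}.
Embedding the annulus in the plane and taking the state spaces of \cite{RoW1} gives the next statement.

\begin{theorem}\label{closure}
There is a degree-preserving linear functor $\Ev$ from $\T$ to finitely generated graded free $A_n$-modules, which sends a web to the equivariant $\mathfrak{gl}_n$ state space of its closure.
It vanishes on a planar diagram with an edge of color greater than $n$.
Rotation of the annulus gives isomorphisms $\Ev(XY)\cong\Ev(YX)$, natural in $X$ and $Y$.
\end{theorem}

We apply $\Ev$ termwise to a complex, with differential $\Ev[1,\partial]$.
By definition,
\begin{equation}\label{chain}
[1,\partial]\circ[W,f]=[W,(\partial W)\circ f],\qquad [W,f]\circ[1,\partial]=[W,f\circ(W\partial)].
\end{equation}
Hence, for complexes $X,Y$ and a web $W$, a chain map $f\colon WX\to YW$ gives a chain map $\Ev[W,f]\colon\Ev(X)\to\Ev(Y)$, and homotopic maps give homotopic maps.

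\subsection{Homology for fundamental colorings}

Every framed link $L$ is the closure of a braid with the blackboard framing.
Color its components by integers $k_1,\dots,k_r\geq0$, and erase the components of color $0$.
Let $T$ be the complex of the colored braid.
Let $e$ be the sum of $\pm kl$ over its crossings, where $k,l$ are the colors and $\pm$ is the sign of the crossing.
We put
\[
C_n(L;k_1,\dots,k_r):=\Ev(T)[-e],
\]
and write $H_n(L;k_1,\dots,k_r)$ for the homology after tensoring with $\Q$ over $A_n$.

\begin{theorem}[\cite{Wu1,Wu2,QR1,ETW}]\label{known}
The homotopy type of $C_n(L;k_1,\dots,k_r)$ is an invariant of the colored framed link.
A split union gives a tensor product.
A $k$-colored unknot gives a free module of rank $\binom nk$ in one homological degree.
The graded Euler characteristic of $H_n(L;k_1,\dots,k_r)$ is the Reshetikhin--Turaev invariant for the colorings $\wedge^{k_i}V$.
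\end{theorem}

We call this the equivariant Wu--Yonezawa complex.
The normalizations in the references differ from ours by grading conventions and by shifts determined by the colors and the linking matrix.
Ours corresponds to $U_v(\mathfrak{gl}_n)$ with $v=q^{-1}$, where the braiding of $V\otimes V$ has the eigenvalues $v$ on the symmetric part and $-v^{-1}$ on the antisymmetric part.

A multiset $\Sigma$ of $n$ complex numbers defines a homomorphism $A_n\to\C$.
We write $H_n^\Sigma$ for the homology after this base change.

\begin{theorem}[Rose--Wedrich \cite{RW}]\label{rw}
If $\Sigma$ consists of $l$ distinct numbers with multiplicities $n_1,\dots,n_l$, then
\[
\dim H_n^\Sigma(L;k_1,\dots,k_r)=\sum\prod_{j=1}^l\dim H_{n_j}(L;k_{1j},\dots,k_{rj}).
\]
The sum runs over all decompositions $k_i=k_{i1}+\dots+k_{il}$ with $0\leq k_{ij}\leq n_j$.
\end{theorem}

\section{Symmetric group and polynomial representations}\label{sec3}

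\subsection{Products of exterior powers}

For a composition $a$, put $\wedge^aV=\wedge^{a_1}V\otimes\dots\otimes\wedge^{a_p}V$.

\begin{lemma}\label{span}
Consider two functions of representations $U_1,\dots,U_r$ with values in an abelian group, both additive in each variable.
If they agree whenever each $U_i$ has the form $\wedge^aV$, then they are equal.
The same holds for homogeneous representations of fixed degrees.
\end{lemma}

\begin{proof}
The characters of the $\wedge^aV$ of degree $d$ are the products of elementary symmetric polynomials of degree $d$.
They span the integral symmetric polynomials of degree $d$.
\end{proof}

The category $\Kb(A_n)$ is the bounded derived category of finitely generated graded $A_n$-modules.
It is idempotent complete and has finite-dimensional spaces of degree zero morphisms, so it is Krull--Schmidt.
Therefore two objects with the same class in its split Grothendieck group are homotopy equivalent.
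We use Lemma \ref{span} with values in this group to obtain homotopy equivalences.

\subsection{Young idempotents in the horizontal trace}

Let $E_a$ be the object $1_a$ of $\T$, and let $\T_0$ be the full subcategory on these objects.
Its morphisms are spanned by the $[W,f]$ with $f\in\Hom(W,W)$, and \eqref{slide} reads $[W,g\circ h]=[W',h\circ g]$.
Let $\widehat\T_0$ be the additive and idempotent completion of its degree zero part.

Let $c_{\lambda,a}$ be the multiplicity of the Specht module of shape $\lambda$ in the representation of $\Sg_d$ induced from the sign character of $\Sg_a$.
We have $c_{\lambda,\lambda'}=1$.
By Schur--Weyl duality,
\begin{equation}\label{sw}
\wedge^aV\cong\bigoplus_{\lambda}V_\lambda^{\oplus c_{\lambda,a}},
\end{equation}
where $V_\lambda=0$ if $\lambda$ has more than $n$ rows.
The following is a part of \cite[Theorem 1.1]{GW}.
We include a proof.

\begin{proposition}\label{young}
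There are objects $E(\lambda)$ of $\widehat\T_0$, indexed by partitions, such that $E_a\cong\bigoplus_\lambda E(\lambda)^{\oplus c_{\lambda,a}}$ for every composition $a$.
\end{proposition}

\begin{proof}
Write $[W]=[W,\id]$.
Applying \eqref{slide} to isomorphisms of any degree, and to inclusions and projections of summands, we see that $[W]$ is additive and depends only on the isomorphism class of $W$ up to shift.
It is also multiplicative.
By Theorem \ref{soergel} we obtain a homomorphism from $\Q[\Sg_d]$ to the degree zero endomorphisms of $E_{(1^d)}$.

Let $\epsilon_a$ be the antisymmetrizing idempotent of $\Sg_a$.
By \eqref{digon}, we have $[M_a][S_a]=a!\,\id$ and $[S_a][M_a]=a!\,\epsilon_a$.
Hence $E_a$ is the image of $\epsilon_a$.
Define $E(\lambda)$ as the image of a primitive idempotent of type $\lambda$.
Such idempotents are conjugate, and $\epsilon_a$ is an orthogonal sum of primitive idempotents of which $c_{\lambda,a}$ have type $\lambda$.
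\end{proof}

\section{Complexes for a $V_\lambda$-colored link}\label{sec4}

\subsection{Sliding webs through a cabled braid}

Let $\beta$ be a braid diagram on $m$ strands, whose strand starting at position $j$ ends at position $w(j)$.
The permutation $w$ acts on $m$-tuples by $(w\mathbf{x})_{w(j)}=\mathbf{x}_j$.

Let $\ba$ be an $m$-tuple of compositions.
We replace the strand starting at $j$ by parallel strands colored by the parts of $\ba_j$, and denote the resulting complex by $T(\ba)\colon\ba\to w\ba$.
A tuple $\bW$ of webs $\bW_j\colon\ba_j\to\bb_j$ is regarded as the web $\bW_1\boxtimes\dots\boxtimes\bW_m\colon\ba\to\bb$.
Tuples of maps are treated in the same way.

Theorem \ref{braid} says that $\bW$ slides through $T$.
We need the slides to be natural.

\begin{proposition}\label{natural}
\begin{itemize}
\item[(1)] For tuples $\bW,\bW'\colon\ba\to\bb$, the complex $\Hom((w\bW)T(\ba),T(\bb)\bW')$ has cohomology only in degree $0$.
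A chain map $(w\bW)T(\ba)\to T(\bb)\bW'$ which vanishes on $H^0$ is null-homotopic.
\item[(2)] There are homotopy equivalences $\varphi_{\bW}\colon(w\bW)T(\ba)\to T(\bb)\bW$ of degree zero such that, up to homotopy, $\varphi_{1}=\id$ and
\begin{align}
(T\bg)\circ\varphi_{\bW'}&=\varphi_{\bW}\circ((w\bg)T)&&\text{for a tuple }\bg\colon\bW'\to\bW,\label{nat}\\
\varphi_{\bW'\bW}&=(\varphi_{\bW'}\bW)\circ((w\bW')\varphi_{\bW})&&\text{for composable }\bW',\bW.\label{mult}
\end{align}
\end{itemize}
\end{proposition}

\begin{proof}
See Section \ref{sec6.1}.
\end{proof}

\subsection{Cabling functor}

Let $L$ be the closure of $\beta$.
Its components correspond to the cycles of $w$, which we number from $1$ to $r$.
We choose one position in each cycle and call it the base position.

For compositions $a^1,\dots,a^r$, let $\ba$ be the tuple with the entry $a^i$ at every position of the $i$-th cycle.
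Then $w\ba=\ba$, and we put
\begin{equation}\label{Fobj}
F_\beta(E_{a^1},\dots,E_{a^r}):=\Ev(T(\ba))[-e].
\end{equation}
This is the Wu--Yonezawa complex of the cable of $L$ in which the copies of the $i$-th component are colored by the parts of $a^i$.
The number $e$ depends only on $\beta$ and the sizes $|a^i|$.

For morphisms $[W_i,f_i]\colon E_{a^i}\to E_{b^i}$, let $\bW$ have the entry $W_i$ at every position of the $i$-th cycle, so that $w\bW=\bW$.
Let $\bff\colon\bW\to\bW$ be $f_i$ at the base position of the $i$-th cycle and the identity at the other positions.
We put
\begin{equation}\label{Fmor}
F_\beta([W_1,f_1],\dots,[W_r,f_r]):=\Ev[\bW,(T\bff)\circ\varphi_{\bW}].
\end{equation}

\begin{proposition}\label{functor}
Formulas \eqref{Fobj} and \eqref{Fmor} define a degree-preserving functor on $\T_0^{\,r}$, linear in each variable, with values in complexes of $A_n$-modules up to homotopy.
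\end{proposition}

\begin{proof}
See Section \ref{sec6.2}.
\end{proof}

Since $\Kb(A_n)$ is idempotent complete, we obtain a functor $F_\beta\colon\widehat\T_0^{\,r}\to\Kb(A_n)$ which is additive in each variable.

\subsection{Definition of the complex and its invariance}\label{sec4.3}

\begin{definition}
For a representation $U\cong\bigoplus_\lambda V_\lambda^{\oplus m_\lambda}$, where $\lambda$ has at most $n$ rows, put $E(U)=\bigoplus_\lambda E(\lambda)^{\oplus m_\lambda}$.
We define
\[
C_n(L;U_1,\dots,U_r):=F_\beta(E(U_1),\dots,E(U_r)).
\]
\end{definition}

\begin{theorem}\label{main1}
Let $n\geq1$.
The homotopy type of $C_n(L;U_1,\dots,U_r)$ depends only on the colored framed link.
It has the properties {\rm(a)}, {\rm(b)}, {\rm(c)} of Theorem \ref{intro1} and is determined by them.
Moreover:
\begin{itemize}
\item[(d)] $H_n(L;U_1,\dots,U_r)$ is finite-dimensional, and $P_n(L;U_1,\dots,U_r)|_{t=-1}$ is the Reshetikhin--Turaev invariant.
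\item[(e)] If the $U_i$ are homogeneous, tensoring one of them with $\det=\wedge^nV$ only shifts the bigrading of the complex.
\end{itemize}
\end{theorem}

\begin{proof}
Suppose that $\lambda$ has more than $n$ rows.
Then $E(\lambda)$ is a summand of $E_{\lambda'}$, and $\lambda_1'>n$.
If $E_{\lambda'}$ is one of the arguments in \eqref{Fobj}, every planar diagram in the complex has an edge of color $\lambda_1'$.
By Theorem \ref{closure}, $F_\beta$ therefore vanishes as soon as one of its arguments is $E(\lambda)$.
Comparing Proposition \ref{young} with \eqref{sw}, we obtain
\begin{equation}\label{key}
C_n(L;\wedge^{a^1}V,\dots,\wedge^{a^r}V)\simeq F_\beta(E_{a^1},\dots,E_{a^r}).
\end{equation}
This contains (a), and (b) holds by definition.

The right side of \eqref{key} is the Wu--Yonezawa complex of a cable of $L$.
By Theorem \ref{known}, it does not depend on $\beta$ or on any other choice.
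By (b) and Lemma \ref{span}, the same is true of $C_n(L;U_1,\dots,U_r)$.

The two complexes compared in (c) are additive in $U$, in $U'$ and in the other colorings.
If all of these are products of exterior powers, \eqref{key} identifies both with the complex of the same colored cable.
Hence Lemma \ref{span} gives (c).
Conversely, (a) and (c) prescribe the complex on products of exterior powers, and then (b) and Lemma \ref{span} give uniqueness.

The Reshetikhin--Turaev invariant is additive and obeys the cabling rule.
By \eqref{key} and Theorem \ref{known}, it equals the Euler characteristic on products of exterior powers.
Lemma \ref{span} gives the equality in general.
The homology is finite-dimensional because the complex has finite rank.
This proves (d).

For (e), fix $\beta$ and the degrees $d_i$ of the $U_i$.
By Lemma \ref{span}, it suffices to treat products of exterior powers and to check that the shift depends only on $\beta$ and the $d_i$.
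Tensoring with $\det$ adds to the cable a component $K_0$ of color $n$.
In an $[n,l]$- or $[l,n]$-crossing with $l\leq n$, every $\Gamma_j$ in \eqref{rickard} except $\Gamma_l$ has an edge of color greater than $n$.
So changing this crossing only shifts the closed complex, by a bidegree proportional to $l$.

We change crossings until $K_0$ is unknotted and lies above the rest of the cable.
Whenever $K_0$ crosses a bundle of parallel strands, the total shift depends only on the sum $d_i$ of their colors.
Finally $K_0$ is a split unknot of color $n$, and it contributes a free module of rank one.
\end{proof}

By (e), up to an overall shift the homology for irreducible colorings depends only on their restrictions to $\sln$.

\subsection{Example: Homology of the unknot}

The cables of the $0$-framed unknot $O_0$ are $0$-framed unlinks, whose homology lies in homological degree $0$.
By Lemma \ref{span}, $P_n(O_0;U)$ is the quantum dimension of $U$.
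In particular,
\begin{equation}\label{unknot}
\dim H_n(O_0;U)=\dim U.
\end{equation}

The $2$-cable of the $1$-framed unknot $O_1$ is the positive Hopf link with both framings $1$.
In our normalization, the Hopf link computation of \cite{Y} and the framing shift of a $2$-colored strand give
\[
P_n(O_1;V\otimes V)=t^{-2}q^{1-2n}[n][n-1]+q^{-3n-1}[n],\qquad
P_n(O_1;\wedge^2V)=t^{-2}q^{2-2n}\frac{[n][n-1]}{[2]},
\]
where $[k]=(q^k-q^{-k})/(q-q^{-1})$.
Therefore
\[
P_n(O_1;\Sym^2V)=t^{-2}q^{-2n}\frac{[n][n-1]}{[2]}+q^{-3n-1}[n].
\]
So for a general coloring a change of framing is more than a shift.
By the uniqueness in Theorem \ref{main1}, this cannot be avoided in a theory with the properties (a)--(c); compare \cite{Dan}.

\section{Branching, splitting and unknot detection}\label{sec5}

\subsection{Branching rule}

\begin{theorem}\label{main2}
Let $\Sigma$ consist of $l$ distinct numbers with multiplicities $n_1,\dots,n_l$, where $\sum_jn_j=n$.
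Write the restriction of $U_i$ to $\GL_{n_1}\times\dots\times\GL_{n_l}$ as $\bigoplus_{\alpha\in I_i}U_{\alpha,1}\otimes\dots\otimes U_{\alpha,l}$, where $U_{\alpha,j}$ is a representation of $\GL_{n_j}$.
Then
\begin{align*}
\dim H_n(L;U_1,\dots,U_r)&\geq\dim H_n^\Sigma(L;U_1,\dots,U_r)\\
&=\sum_{\alpha_1\in I_1,\dots,\alpha_r\in I_r}\ \prod_{j=1}^l\dim H_{n_j}(L;U_{\alpha_1,j},\dots,U_{\alpha_r,j}).
\end{align*}
\end{theorem}

\begin{proof}
The complex $C_n$ is homotopy equivalent to one whose differential vanishes after tensoring with $\Q$.
That complex has total rank $\dim H_n$, which gives the inequality.

By (b), the last expression does not depend on the chosen decompositions, and both sides of the equality are additive in each $U_i$.
The restriction of $\wedge^kV$ is $\bigoplus_{k_1+\dots+k_l=k}\wedge^{k_1}\Q^{n_1}\otimes\dots\otimes\wedge^{k_l}\Q^{n_l}$.
So, by \eqref{key}, for products of exterior powers the equality is Theorem \ref{rw} applied to a cable of $L$.
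Lemma \ref{span} finishes the proof.
\end{proof}

\subsection{Link splitting inequality}

Let $L'$ consist of the first $s$ components of $L$, and $L''$ of the others.
An inequality cannot be extended by Lemma \ref{span}, since that would require subtraction.
We therefore deform the whole cabling functor.

\begin{proposition}\label{deform}
There is a functor $G$ from $\T_0^{\,r}$ to finitely generated $\Q[y]$-modules, linear in each variable, with the following properties.
\begin{itemize}
\item[(1)] There is a natural injection $G/yG\to H(F_\beta\otimes_{A_n}\Q)$.
\item[(2)] The rank of $G(E_{a^1},\dots,E_{a^r})$ is
\[
\dim H_n(L';\wedge^{a^1}V,\dots,\wedge^{a^s}V)\cdot\dim H_n(L'';\wedge^{a^{s+1}}V,\dots,\wedge^{a^r}V).
\]
\end{itemize}
\end{proposition}

\begin{proof}
See Section \ref{sec6.3}.
\end{proof}

\begin{theorem}\label{main3}
For all representations $U_1,\dots,U_r$,
\[
\dim H_n(L;U_1,\dots,U_r)\geq\dim H_n(L';U_1,\dots,U_s)\cdot\dim H_n(L'';U_{s+1},\dots,U_r).
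\]
In particular, $\dim H_n(K;U\otimes U')\geq\dim H_n(K;U)\cdot\dim H_n(K;U')$ for a knot $K$.
\end{theorem}

\begin{proof}
We extend $G$ and the injection to $\widehat\T_0^{\,r}$.
A finitely generated $\Q[y]$-module $N$ satisfies $\operatorname{rank}N\leq\dim N/yN$.
Hence $\operatorname{rank}G\leq\dim H(F_\beta\otimes_{A_n}\Q)$ on every object.
In particular, $G$ has rank $0$ when an argument is $E(\lambda)$ and $\lambda$ has more than $n$ rows.

The rank of $G(E(U_1),\dots,E(U_r))$ is additive in each $U_i$.
By the previous sentence on partitions with more than $n$ rows, Proposition \ref{young} and Proposition \ref{deform}(2), it equals the right side of the inequality on products of exterior powers.
By Lemma \ref{span} it always does, and the inequality follows.
For the last statement, apply it to the $2$-cable of $K$ and use (c).
\end{proof}

\subsection{Unknot detection and exponential growth}\label{sec5.3}

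Kronheimer and Mrowka proved that the reduced Khovanov homology of a nontrivial knot has rank greater than one \cite[Section 1]{KM}.
We need the following standard consequence.

\begin{lemma}\label{four}
A nontrivial knot $K$ satisfies $\dim\mathrm{Kh}(K;\Q)\geq4$.
\end{lemma}

\begin{proof}
Consider the Khovanov complex for the Frobenius algebra $\Q[\tau][X]/(X^2-\tau)$.
A base point makes it a complex of graded free $\Q[X]$-modules.
Its quotient by $X$ is the reduced complex, and its quotient by $X^2$ is the unreduced one.
Up to homotopy it is a sum of $f$ copies of $\Q[X]$ and $p$ complexes $X^k\colon\Q[X]\to\Q[X]$ with $k\geq1$.
The reduced rank $f+2p$ is greater than one, and it is odd because the Jones polynomial takes the value $1$ at $1$.
Hence $f+p\geq2$, and the unreduced dimension is at least $2f+2p\geq4$.
\end{proof}

\begin{theorem}\label{main4}
Let $n\geq2$, let $K$ be a knot with any framing, and let $z$ and $g_K$ be as in Theorem \ref{intro2}.
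\begin{itemize}
\item[(1)] For every representation $U$, we have $\dim H_n(K;U)\geq\tr_U(g_K)$.
\item[(2)] Put $\nu=\sum_{i\leq n/2}(\lambda_i-\lambda_{n+1-i})$. Then
\[
\dim H_n(K;V_\lambda)\geq\dim V_\lambda+z^{\nu}+z^{-\nu}-2\geq z^\nu.
\]
Here $\nu\geq\lambda_1-\lambda_n$, and $z\geq2+\sqrt3$ if $K$ is nontrivial.
\item[(3)] If $K$ has framing $0$ and $\lambda_1>\lambda_n$, then $\dim H_n(K;V_\lambda)=\dim V_\lambda$ if and only if $K$ is the unknot.
\end{itemize}
\end{theorem}

\begin{proof}
(1) First let $n=2$.
Put $\kappa=z+z^{-1}$ and $h_k=\dim H_2(K;\Sym^kV)$.
We have $h_0=1$, and $h_1=\kappa$ because $H_2(K;V)$ is the Khovanov homology up to regrading.
For $k\geq1$,
\[
\Sym^kV\otimes V\cong\Sym^{k+1}V\oplus(\Sym^{k-1}V\otimes\det).
\]
So (b), (e) and Theorem \ref{main3} give $h_{k+1}+h_{k-1}\geq\kappa h_k$.

The positive numbers $u_k=z^k+z^{k-2}+\dots+z^{-k}$ satisfy $u_0=1$, $u_1=\kappa$ and $u_{k+1}+u_{k-1}=\kappa u_k$.
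Therefore
\[
h_{k+1}u_k-h_ku_{k+1}\geq h_ku_{k-1}-h_{k-1}u_k\geq\dots\geq h_1u_0-h_0u_1=0.
\]
Thus $h_k/u_k$ is nondecreasing, and $h_k\geq u_k=\tr_{\Sym^kV}(g_K)$.
By (b) and (e), this proves (1) for $n=2$.

For $\GL_1$, (b) and (e) give $\dim H_1(K;U)=\dim U=\tr_U(1)$.
For general $n$, apply Theorem \ref{main2} with $\lfloor n/2\rfloor$ multiplicities equal to $2$, and one equal to $1$ if $n$ is odd.
Each factor on its right side is at least the trace of the corresponding block of $g_K$.
The sum of the products of these traces is $\tr_U(g_K)$.

(2) The eigenvalues of $g_K$ on $V_\lambda$ are integral powers $z^j$.
Since $g_K$ is conjugate to its inverse, the eigenvalues other than $1$ come in pairs $z^j,z^{-j}$, and each pair has sum at least $2$.
Every permutation of $\lambda$ is a weight of $V_\lambda$, so $z^{\nu}$ is an eigenvalue.
With (1), this gives the first inequality.
The second holds because $\dim V_\lambda\geq2$ unless $\nu=0$.
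The bound on $z$ is Lemma \ref{four}.

(3) If $K$ is nontrivial, then $z>1$ and $\nu\geq1$, so (2) gives $\dim H_n(K;V_\lambda)>\dim V_\lambda$.
The converse is \eqref{unknot}.
\end{proof}

\section{Proof of Propositions}\label{sec6}

\subsection{Proof of Proposition \ref{natural}}\label{sec6.1}

We fix maps between braid complexes by their effect on cohomology.
This method goes back to R. Rouquier \cite{Rou}, and it is used for the naturality of the braiding of ordinary Soergel bimodules in \cite{LMRSW}.

Permuting tensor factors gives a ring isomorphism $R^{\ba}=\bigotimes_jR^{\ba_j}\to R^{w\ba}$.
Let $\Pi(\ba)$ be $R^{w\ba}$, made into an $(R^{w\ba},R^{\ba})$-bimodule by this isomorphism.
It is an invertible bimodule.

\begin{lemma}\label{coh}
The cohomology of $T(\ba)$ lies in degree $0$, and $H^0(T(\ba))\cong\Pi(\ba)\{e\}$.
\end{lemma}

\begin{proof}
The map $\pi$ is surjective and $\iota$ is injective.
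The kernel of $\pi$ and the cokernel of $\iota$ are the bimodule $R$ twisted by $s_1$, with the shifts $\{1\}$ and $\{-1\}$.
All these bimodules are free on each side.
So the K\"unneth formula proves the lemma when all colors are $1$.

In general, let $\ba^\circ$ be the tuple obtained by splitting every part of $\ba$ into ones.
Sliding the complete splits through the braid gives
\[
R\otimes_{R^{w\ba}}T(\ba)\simeq T(\ba^\circ)
\]
as complexes of $(R,R^{\ba})$-bimodules.
The ring $R$ is free over $R^{w\ba}$, with a basis containing $1$.
Hence $H^i(T(\ba))=0$ for $i\neq0$, and $N=H^0(T(\ba))$ is an $(R^{w\ba},R^{\ba})$-subbimodule of $R\otimes_{R^{w\ba}}N\cong\Pi(\ba^\circ)\{e\}$.

Since $N$ generates this graded cyclic $R$-module, it contains the generator of lowest degree.
So $N$ contains $\Pi(\ba)\{e\}$.
The quotient vanishes after tensoring with $R$, and therefore it is zero.
\end{proof}

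(1) The complex $T(\bb)$ is invertible.
So $\Hom(T(\bb)\bW,T(\bb)\bW')$ has cohomology only in degree $0$, where it is $\Hom(\bW,\bW')$.
Webs are free on each side, so $H^0(T(\bb)\bW)=H^0(T(\bb))\bW$.
Since $H^0(T(\bb))$ is an invertible bimodule, $H^0$ is a bijection from homotopy classes of chain maps to bimodule maps between the cohomologies.

By Theorem \ref{braid}, $(w\bW)T(\ba)$ is homotopy equivalent to $T(\bb)\bW$.
So both conclusions hold with $(w\bW)T(\ba)$ as the source.
This proves (1).

(2) Fix an isomorphism as in Lemma \ref{coh} for each $\ba$.
The tuples $\ba$ and $\bb$ have the same $e$.
By the bijection just proved, homotopy classes of chain maps $(w\bW)T(\ba)\to T(\bb)\bW'$ correspond to bimodule maps $(w\bW)\Pi(\ba)\to\Pi(\bb)\bW'$.

As vector spaces, $(w\bW)\Pi(\ba)=\bigotimes_j\bW_{w^{-1}(j)}$ and $\Pi(\bb)\bW=\bigotimes_j\bW_j$.
The permutation of the tensor factors is a bimodule isomorphism of degree zero between them.
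Let $\varphi_{\bW}$ be the corresponding homotopy class.
It is a homotopy equivalence, because the bijection above reflects isomorphisms.
The permutation of tensor factors commutes with tensor products of maps and with factorwise composition of bimodules.
So the three required identities hold on $H^0$.
By (1), they hold up to homotopy.
\qed

\subsection{Proof of Proposition \ref{functor}}\label{sec6.2}

All equalities of chain maps in this section are up to homotopy.
For fixed webs $W_i$, formula \eqref{Fmor} is linear in each $f_i$ and preserves degrees.
It sends identities to identities.
It preserves composition, because the interchange law and \eqref{mult} give
\begin{align*}
\bigl(((T\bff')\circ\varphi_{\bW'})\bW\bigr)\circ\bigl(\bW'((T\bff)\circ\varphi_{\bW})\bigr)
&=(T\bff'\bW)\circ(T\bW'\bff)\circ(\varphi_{\bW'}\bW)\circ(\bW'\varphi_{\bW})\\
&=T\bigl((\bff'\bW)\circ(\bW'\bff)\bigr)\circ\varphi_{\bW'\bW}.
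\end{align*}

It remains to check the relation $[W,g\circ h]=[W',h\circ g]$ in the $i$-th variable, where $h\colon W\to W'$ and $g\colon W'\to W$.
We carry $g$ once around the component.
This is an instance of the cyclicity of traces in a bicategory; compare \cite{PS}.

For any tuple of webs $\bZ\colon\ba\to\bb$, not necessarily constant on cycles, and any tuple of maps $\bh\colon\bZ\to w\bZ$, put
\[
\langle\bZ,\bh\rangle:=\Ev[w\bZ,(T\bh)\circ\varphi_{\bZ}].
\]
The map \eqref{Fmor} is $\langle\bW,\bff\rangle$.
For tuples $\bg\colon\bZ'\to\bZ$ and $\bh\colon\bZ\to w\bZ'$, relations \eqref{slide} and \eqref{nat} give
\begin{equation}\label{move}
\begin{split}
\langle\bZ,(w\bg)\circ\bh\rangle
&=\Ev[w\bZ',(T\bh)\circ\varphi_{\bZ}\circ((w\bg)T)]\\
&=\Ev[w\bZ',(T\bh)\circ(T\bg)\circ\varphi_{\bZ'}]
=\langle\bZ',\bh\circ\bg\rangle .
\end{split}
\end{equation}

Let $j_0$ be the base position of the $i$-th cycle, let $\ell$ be the length of this cycle, and put $j_k=w^{-k}(j_0)$.
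On this cycle, a tuple $\bZ\to w\bZ$ is a closed chain of maps
\[
\bZ_{j_0}\to\bZ_{j_1}\to\dots\to\bZ_{j_\ell}=\bZ_{j_0}.
\]
We start from the chain in which all terms are $W$ and the arrows are $g\circ h,\id,\dots,\id$.
Take $\bg$ to be $g$ at the position $j_k$ and the identity elsewhere.
Then \eqref{move} replaces the term $W$ at $j_k$ by $W'$, and moves the factor $g$ from the arrow entering this term to the arrow leaving it.
We do this for $k=1,\dots,\ell$ in turn.
At the end all terms are $W'$ and the arrows are $h\circ g,\id,\dots,\id$.
This is the required relation.
\qed

\subsection{Proof of Proposition \ref{deform}}\label{sec6.3}

We use a one-parameter form of the link splitting deformation of \cite{BS,GH,HRW2}.
The obstruction argument in Step 1 and the crossing change map in Step 3 follow \cite{GH,HRW2}.
In this section we forget the $q$-grading and the shift $[-e]$, and we write $\overline\Ev=\Ev\otimes_{A_n}\Q$.

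\medskip\noindent
{\bf Step 1: Lifts.}
Mark the strands of $\beta$ which belong to $L'$, together with their parallel copies.
At each level of the cabled braid, let $\omega$ be the sum of the variables of the marked strands.
For a complex of webs $X$ between two such marked objects, let $\theta_X$ be the left multiplication by $\omega$ minus the right multiplication by $\omega$.
It commutes with all bimodule maps, and $\theta_{XY}=\theta_XY+X\theta_Y$.

Let $y$ be a variable of homological degree $2$.
A \emph{lift} of a bounded complex $(X,\partial)$ is $X^y=X[y]$ with a $\Q[y]$-linear operator
\[
\delta=\partial+y\delta_1+y^2\delta_2+\cdots,\qquad\delta^2=y\theta_X,
\]
where $\delta_k$ is a bimodule map of homological degree $1-2k$.
The sum is finite.
A composite of lifts, formed with the Koszul sign rule, is a lift of the composite.
A tuple of webs $\bW$ has $\theta_{\bW}=0$, because the sum of all variables of a bundle acts equally on both sides of $\bW_j$.
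So $\bW$ is lifted by $\delta=0$.

For two lifts, $\Hom(X^y,Y^y)=\Hom(X,Y)[y]$ is a complex under the graded commutator with $\delta$.
Closed maps and homotopies of lifts refer to this complex.

\begin{lemma}\label{lift}
\begin{itemize}
\item[(1)] If $\Hom(X,Y)$ has no cohomology in negative degrees, then reduction modulo $y$ is a bijection $H^0\Hom(X^y,Y^y)\to H^0\Hom(X,Y)$.
\item[(2)] The complex $T(\ba)$ of a cabled braid with marked strands has a lift $T^y(\ba)$.
Up to homotopy equivalence, the lift depends only on the marked colored braid.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Put $N=\Hom(X^y,Y^y)$.
We have the exact sequence
\[
H^{i-2}(N)\xrightarrow{\ y\ }H^i(N)\to H^i\Hom(X,Y)\to H^{i-1}(N).
\]
Since $N$ is bounded below, induction on $i$ gives $H^i(N)=0$ for $i<0$.
The case $i=0$ then gives the claim.

(2) The map $\theta$ vanishes on $\Pi(\ba)$.
By Lemma \ref{coh} and Proposition \ref{natural}(1), we can write $\theta=\partial\delta_1+\delta_1\partial$.

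Suppose that $k\geq2$ and that $D=\partial+y\delta_1+\dots+y^{k-1}\delta_{k-1}$ satisfies $D^2\equiv y\theta+y^ko$ modulo $y^{k+1}$.
Since $D$ commutes with $D^2$ and with $\theta$, the map $o$ commutes with $\partial$.
Its degree $2-2k$ is negative.
By Proposition \ref{natural}(1), there is $\delta_k$ with $\partial\delta_k+\delta_k\partial=-o$.
This constructs a lift inductively.

For uniqueness, lift a homotopy equivalence and its inverse by (1).
By (1) again, the two composites are homotopic to the identities.
\end{proof}

\noindent
{\bf Step 2: The functor $G$.}
By Proposition \ref{natural}(1) and Lemma \ref{lift}(1), each $\varphi_{\bW}$ lifts to a closed map
\[
\varphi^y_{\bW}\colon(w\bW)T^y(\ba)\to T^y(\bb)\bW,
\]
unique up to homotopy.
It is a homotopy equivalence, by the last argument in the proof of Lemma \ref{lift}.
The identities of Proposition \ref{natural}(2) hold for $\varphi^y$ up to homotopy, since they hold modulo $y$.

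Let $\ba$ be constant on cycles.
The marking is also constant on cycles, so \eqref{slide} with $W=W'=1$ and $g=\omega$ gives $[1,\theta]=0$.
Hence $\overline\Ev(T^y(\ba))$ is a complex of free $\Q[y]$-modules of finite total rank.
By \eqref{chain}, closed maps and homotopies of lifts induce chain maps and homotopies of these complexes.

The proof in Section \ref{sec6.2} used only \eqref{slide} and the identities of Proposition \ref{natural}(2).
It therefore applies to $T^y$ and $\varphi^y$.
We obtain a functor, linear in each variable, with
\[
G(E_{a^1},\dots,E_{a^r})=H\bigl(\overline\Ev(T^y(\ba))\bigr).
\]
Modulo $y$, the complexes and maps are those of $F_\beta\otimes_{A_n}\Q$.
The long exact sequence for multiplication by $y$ gives the natural injection in Proposition \ref{deform}(1).

\medskip\noindent
{\bf Step 3: Crossing changes.}
Fix $\ba$ and let $\rho(\beta)$ be the rank of $H(\overline\Ev(T^y(\ba)))$.
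We show that $\rho(\beta)$ is unaffected by changing a crossing of $\beta$ between a marked and an unmarked strand.

As with the wide edges of \cite{Y}, we first pass to $1$-colored crossings.
Let $\mathbf S\colon\ba\to\ba^\circ$ and $\mathbf M\colon\ba^\circ\to\ba$ be the tuples of complete splits and merges, and put $c=\prod_j\ba_j!$.
By \eqref{digon} and the equivalence $\varphi^y_{\mathbf S}$,
\begin{equation}\label{wide}
T^y(\ba)^{\oplus c}\cong\mathbf M\,\mathbf S\,T^y(\ba)\simeq\mathbf M\,T^y(\ba^\circ)\,\mathbf S.
\end{equation}
By Lemma \ref{lift}(2), we may take $T^y(\ba^\circ)$ to be a composite of lifts of $1$-colored crossings.

Consider one such crossing.
Let $\varepsilon_1,\varepsilon_2\in\{0,1\}$ record whether the strands ending at the positions $1,2$ are marked.
Since $x_1+x_2$ acts equally on both sides, $\theta$ is the multiplication by $(\varepsilon_1-\varepsilon_2)(x_1\otimes1-1\otimes x_2)$.
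Both $\pi\iota$ and $\iota\pi$ are the multiplication by $x_1\otimes1-1\otimes x_2$.
Put $u=(\varepsilon_1-\varepsilon_2)y$.
The positive and the negative crossing are then lifted by the operators
\[
\delta_+=\pi+u\,\iota,\qquad\delta_-=\iota+u\,\pi
\]
on $(B_1\oplus R)[y]$.

The map $\psi$ which is $1$ on $B_1$ and $u$ on $R$ has homological degree zero and satisfies $\psi\delta_+=\delta_-\psi$.
If exactly one of the two strands is marked, $\psi$ becomes an isomorphism after inverting $y$.
We apply $\psi$ at all $1$-colored crossings which come from the chosen crossing of $\beta$.
By \eqref{wide}, the number $c\,\rho(\beta)$ does not change.

\medskip\noindent
{\bf Step 4: Split braids.}
By Step 3, we may assume that marked strands always pass over unmarked strands.
This does not alter the framed links $L'$ and $L''$.
The two layers can now be moved apart in the solid torus.
So $\beta=\gamma^{-1}(\beta'\sqcup\beta'')\gamma$ for some braid $\gamma$, where $\beta'$ consists of the marked strands, and $\beta'$, $\beta''$ have the closures $L'$, $L''$.

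The natural isomorphisms $\Ev(XY)\cong\Ev(YX)$ of Theorem \ref{closure}, multiplied by Koszul signs, extend to lifts.
Together with Lemma \ref{lift}(2), they give $\rho(\beta)=\rho(\beta'\sqcup\beta'')$, where the colors are carried along $\gamma$.

On the complex of the cabled braid $\beta'\sqcup\beta''$ we have $\theta=0$, so $\delta=\partial$ is a lift.
Hence $\rho(\beta'\sqcup\beta'')$ is the dimension of the Wu--Yonezawa homology of the split union of the cables of $L'$ and $L''$.
By Theorem \ref{known} and \eqref{key}, this is the product in Proposition \ref{deform}(2).
\qed

\end{document}
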